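\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=22mm]{geometry}
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=*}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Higher Hamiltonians for affine Gaudin models]{Higher Hamiltonians for affine Gaudin models and their eigenvalues on Bethe vectors}
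\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum Gaudin model of any untwisted affine Kac--Moody algebra has a Hamiltonian density for every positive exponent. The integrals of these densities over Pochhammer contours commute, are invariant under the diagonal action, and have the hypergeometric eigenvalues conjectured by Lacroix, Vicedo and Young. The construction promotes the Bethe roots to commuting operators and integrates a classical density past them, as one integrates past screening currents. Along the way we show that, for generic weights and sufficiently many sites, the Bethe ansatz accounts for the entire spectrum at a given depth.
\end{abstract}

\maketitle

\section{Introduction}

Few quantum integrable systems are as well understood as the Gaudin model of a finite-dimensional simple Lie algebra. Its quadratic Hamiltonians are elementary. Feigin, Frenkel and Reshetikhin \cite{FFR} obtained a family of commuting Hamiltonians for each exponent from the centre of the affine vertex algebra at the critical level. The eigenvalues are the coefficients of an oper for the Langlands dual algebra, and this description of the spectrum is complete \cite{Ryb}.

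Feigin and Frenkel \cite{FF} proposed that the same picture should hold for affine Kac--Moody algebras, where it would govern the quantisation of soliton equations. Many integrable field theories were later recognised as classical affine Gaudin models \cite{Vic}, and their classical higher charges are known \cite{EHMM,LMV}. The quantum problem has proved much harder. The method of \cite{FFR} would require a critical level for double loop algebras, and the corresponding free field calculations diverge \cite{You}.

A precise conjecture emerged when Lacroix, Vicedo and Young \cite{LVY1} computed the normal form of an affine oper. Its coefficients are defined only up to twisted derivatives, so the invariants of the oper are integrals over Pochhammer contours. They conjectured that the higher Hamiltonians are integrals of the same shape, with one density for each of the infinitely many positive exponents. They constructed the cubic density for $\widehat{\mathfrak{sl}}_n$ \cite{LVY2}, and Franzini and Young \cite{FY} constructed the quartic density for $\widehat{\mathfrak{sl}}_2$; see also \cite{KLT} for applications to sigma models. These results rest on direct computation, and we know of no earlier construction for general exponents.

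Here we prove the conjecture of \cite{LVY1} for all untwisted affine algebras and all exponents. The densities we obtain are normally ordered differential polynomials in the Gaudin currents, independent of the number and positions of the sites. We give no closed formula for them. The known examples are also zero modes of vertex algebra fields \cite{LVY2,FY}. This further property is not part of the conjecture as stated below, and we do not prove it.

Our handling of contours resembles that of Nakano, Orosz Hunziker, Ros Camacho and Wood \cite{NORW}, who build intertwining operators by integrating screening currents over Pochhammer contours. They compare two placements of a contour, observe that these differ by a small circle, and show that this circle contributes nothing because of a total derivative. They also obtain new operators by differentiating in a deformation parameter. We use a similar comparison of contours twice. A circle about a Bethe root, which is the position of a screening current in \cite{FFR}, contributes nothing, and this makes the Hamiltonians well defined. A circle about an additional site of infinitesimal weight does contribute, and its contribution produces the density.

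Several other ingredients have precedents. Recovering an element of a completed enveloping algebra from its action on Verma modules goes back to Kac \cite{Kac84}. The count of real Bethe solutions is Varchenko's \cite{Var}, and the differential equation in Section~\ref{sec:simple} is the reproduction procedure of Mukhin and Varchenko \cite{MV}. The final integration is the homotopy formula of the calculus of variations \cite{Olv}.

The material is arranged as follows. Section~\ref{sec:prelim} fixes notation, recalls the Bethe ansatz and affine opers, and states Conjecture~\ref{conj}. In Section~\ref{sec:roots} we adjoin auxiliary sites and express the Bethe roots as functions of their quadratic Hamiltonians. In Section~\ref{sec:simple} we show that these roots are generically simple. The contour integrals are constructed and lifted to the enveloping algebra in Section~\ref{sec:ham}. Their densities are found in Section~\ref{sec:dens}, where Theorem~\ref{thm:main} completes the proof.

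\section{Algebras, Hamiltonians and opers}\label{sec:prelim}

\subsection{Affine algebras and completed enveloping algebras}

Let $\g=\n_-\oplus\h\oplus\n_+$ be an untwisted affine Kac--Moody algebra \cite{Kac}, and identify $\h$ with $\h^*$ by the normalised invariant form. We write $\alpha_c$, $c\in I$, for the simple roots and call $c$ a \emph{colour}. The generators are scaled so that $[e_c,f_c]=\alpha_c$. Let $\delta$ be the basic imaginary root and $\rho$ a Weyl vector. The level of a weight $\lambda$ is $(\lambda,\delta)$, and we set
\[
h^\vee=(\rho,\delta),\qquad C(\lambda)=\tfrac12(\lambda,\lambda+2\rho).
\]
A \emph{depth} is a sum $\beta=\sum_c\beta_c\alpha_c$ with $\beta_c\in\mathbb{Z}_{\ge0}$. Its height is $|\beta|=\sum_c\beta_c$.

For $\lambda=(\lambda_1,\dots,\lambda_N)$, let $\MM=\MM(\lambda)=\bigotimes_iM_{\lambda_i}$ be the tensor product of Verma modules, with highest weight vector $\vv=\bigotimes_i\vv_i$. Let $\MM_\beta$ be its subspace of diagonal weight $\sum_i\lambda_i-\beta$. We identify $\MM$ with $U(\n_-)^{\otimes N}$, so that operators on $\MM_\beta$ may depend holomorphically on $\lambda$.

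Fix ordered bases of root vectors in $\n_\mp$, and let $F_a$ and $E_b$ denote the ordered monomials in $U(\n_-)^{\otimes N}$ and $U(\n_+)^{\otimes N}$. A \emph{series} is a formal sum
\begin{equation}\label{eq:series}
\sum_{a,b}F_a\,\phi_{ab}\,E_b
\end{equation}
over pairs of a fixed total weight, where the $\phi_{ab}$ are functions on $(\h^*)^N$. Only finitely many terms act non-trivially on each $\MM_\beta$. The \emph{degree} of a series with polynomial coefficients is the supremum of the Poincar\'e--Birkhoff--Witt degrees of its terms. The series of finite degree span an algebra $\hU_N$, which lies in the completion used in \cite{LVY1}.

We call weights \emph{generic} if they avoid a suitable countable union of hyperplanes stable under the root lattice. A Verma module is irreducible for generic weights, and also for generic weights of level zero \cite{KK}. Its Shapovalov pairing is then non-degenerate. Induction on the weight of $E_b$ shows that any family of homogeneous operators on the generic $\MM(\lambda)$ is given by a unique series, with coefficients defined at generic weights.

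The \emph{symbol} of a series is obtained by reading the basis vectors as commuting coordinates of a point $(x_1,\dots,x_N)\in(\g^*)^N$. Ordered monomials respect the coalgebra structure. Thus the coproduct in the $i$th factor replaces $x_i$ by $x_i+x_i'$, and the counit sets $x_i=0$. Statements about symbols are understood separately for each total weight of $E_b$, where only finitely many monomials $F_a$ and $E_b$ occur.

\subsection{The Bethe ansatz}

A \emph{site} is a point $z_i$ together with a weight $\lambda_i$, whose level we denote by $k_i$. Unless stated otherwise, the points are distinct and finite. If $\Omega$ is the canonical element of the invariant form, the quadratic Hamiltonians
\[
H_i=\sum_{i'\ne i}\frac{\Omega_{ii'}}{z_i-z_{i'}}
\]
commute with each other and with the diagonal action of $\g$.

Let $\Y_\beta=\prod_c\PP(\CC[z]_{\le\beta_c})$ be the variety of tuples $y=(y_c)$ of non-zero polynomials with $\deg y_c\le\beta_c$, each taken up to a scalar. It is smooth and compact of dimension $|\beta|$. We write $1$ for the constant tuple and put
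\[
u_y(z)=\sum_i\frac{\lambda_i}{z-z_i}-\sum_c\alpha_c\frac{y_c'(z)}{y_c(z)},\qquad
R[u]=\tfrac12(u,u)-(\rho,u').
\]
If $u=\mu/(z-t)+r(z)$ with $r$ regular at $t$, then
\begin{equation}\label{eq:local}
R[u]=\frac{C(\mu)}{(z-t)^2}+\frac{(\mu,r(t))}{z-t}+O(1).
\end{equation}
We call $y$ a \emph{Bethe solution} if the zeros of $\prod_cy_c$ are simple, avoid the sites, and are not poles of $R[u_y]$. Since $C(-\alpha_c)=0$, the last condition is the usual system of Bethe equations. A Bethe solution satisfies
\begin{equation}\label{eq:ric}
R[u_y]=\sum_i\left(\frac{C(\lambda_i)}{(z-z_i)^2}+\frac{\eps_i}{z-z_i}\right)
\end{equation}
for certain numbers $\eps_i=\eps_i(y)$.

\begin{prop}[Schechtman, Varchenko \cite{SV}; Reshetikhin, Varchenko \cite{RV}]\label{prop:bethe}
Let $y$ be a Bethe solution with zeros $t_a$ of colours $c(a)$, and set
\[
\omega_y=\sum\bigotimes_i\frac{f_{c(a_1)}\cdots f_{c(a_n)}\vv_i}{(t_{a_1}-t_{a_2})\cdots(t_{a_{n-1}}-t_{a_n})(t_{a_n}-z_i)}.
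\]
The sum runs over all distributions of the zeros into $N$ ordered lists, and $(a_1,\dots,a_n)$ is the $i$th list. Then $H_i\omega_y=\eps_i(y)\omega_y$. This holds for the contragredient Lie algebra $\g(B)$ of any symmetric complex matrix $B$.
\end{prop}

\subsection{Affine opers}

Let $\EE$ be the multiset of positive exponents of the Langlands dual algebra of $\g$, whose Cartan subalgebra is $\h^*$. Let $p_{-1}$ be the sum of its negative Chevalley generators, and let $p_j$, $j\in\EE$, be the positive generators of its principal Heisenberg subalgebra. For an $\h^*$-valued function $u$, set
\[
\varphi=(u,\delta),\qquad \cP=\exp\int\varphi\,\dd z,\qquad s_j=-j/h^\vee,\qquad D_j=\partial_z+s_j\varphi.
\]
For $u=u_y$ we have $\varphi=\sum_ik_i/(z-z_i)$, independently of $y$. The \emph{weight} of a differential monomial in $u$ is the number of factors plus the number of derivatives.

\begin{prop}[Lacroix, Vicedo, Young \cite{LVY1}]\label{prop:oper}
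There are differential polynomials $v_j[u]$ of weight $j+1$ such that $\partial_z+p_{-1}-u$ is gauge equivalent to
\[
\partial_z+p_{-1}-\frac{\varphi}{h^\vee}\rho+\sum_{j\in\EE}v_j[u]\,p_j.
\]
In any other connection of this form in the same gauge class, the $j$th coefficient differs from $v_j[u]$ by an element of the image of $D_j$. Suppose that $u=-\alpha_c/(z-t)+r(z)$, with $r$ regular at $t$ and $(\alpha_c,r(t))=0$. Then one such connection is regular at $t$, and hence $\cP^{s_j}v_j[u]\,\dd z$ has zero residue at $t$.
\end{prop}

The weight of $v_j$ is read off from the grade by grade construction of the gauge transformation. The $v_j$ are twisted versions of the conserved densities of Drinfeld and Sokolov \cite{DS}.

A Pochhammer contour is the commutator of loops about two sites. Its winding number about every site is zero, so $\cP^{s_j}$ is single-valued along it. In formulae involving $\hU_N$ we regard the levels $k_i$ as central elements.

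\begin{conj}[Lacroix, Vicedo, Young {\cite[Sec.~5]{LVY1}}]\label{conj}
For each $j\in\EE$ there is a $\hU_N$-valued rational function $S_j(z)$ of degree at most $j+1$ with the following properties.
\begin{enumerate}
\item For $j,j'\in\EE$ there are $\hU_N$-valued rational functions $\mathcal A,\mathcal B$ with
\[
[S_j(z),S_{j'}(w)]=D_{j,z}\mathcal A(z,w)+D_{j',w}\mathcal B(z,w).
\]
\item If $X$ is a diagonally embedded element of $\g$ or one of the $H_i$, then $[X,S_j(z)]=D_j\mathcal C(z)$ for a $\hU_N$-valued rational function $\mathcal C$.
\item For every Pochhammer contour $\Gamma$ and Bethe solution $y$,
\[
\left(\int_\Gamma\cP^{s_j}S_j(z)\,\dd z\right)\omega_y=\left(\int_\Gamma\cP^{s_j}v_j[u_y]\,\dd z\right)\omega_y.
\]
\end{enumerate}
\end{conj}

\section{Bethe roots as operators via a deformation of the Cartan matrix}\label{sec:roots}

Throughout Sections~\ref{sec:roots} and~\ref{sec:simple} we fix $m\ge1$, consider only depths of height at most $m$, and put $n_0=m^2+6m+2$.

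\subsection{Separating sites}

Set
\[
K_i=\eps_i(1)-H_i,\qquad \pi_i(y)=\sum_c(\lambda_i,\alpha_c)\frac{y_c'(z_i)}{y_c(z_i)}.
\]
The function $\pi_i$ is defined where no $y_c$ vanishes at $z_i$, so at most $m$ of the $\pi_i$ are undefined at any point of $\Y_\beta$. By \eqref{eq:local}, $K_i\omega_y=\pi_i(y)\omega_y$.

\begin{lemma}\label{lem:sep}
Consider $n\ge n_0$ sites. Outside a closed subvariety of codimension at least two in the space of their positions and weights, the following holds. For every $\beta$ and every set $S$ of at least $n-2m$ sites, $(\pi_i)_{i\in S}$ is an injective immersion on the open subset of $\Y_\beta$ where it is defined. The same is true with $I$ replaced by a subset of colours.
\end{lemma}

\begin{proof}
Fix the positions. If $y\ne\tilde y$, then for some $c$ the function $y_c'/y_c-\tilde y_c'/\tilde y_c$ is non-zero and has fewer than $2m$ finite zeros. Hence at least $n-4m$ of the equations $\pi_i(y)=\pi_i(\tilde y)$, $i\in S$, are non-trivial linear conditions, each on a different $\lambda_i$. The pairs $(y,\tilde y)$ form a family of dimension at most $2m$. So injectivity fails in codimension at least $n-6m\ge2$. For a non-zero tangent vector $\dot y$, apply the same count to $(\dot y_c/y_c)'$. Finally take the Zariski closure of the union of the resulting constructible sets.
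\end{proof}

We call collections of sites outside this subvariety \emph{separating}.

\subsection{Deforming the Cartan matrix}

Let $B=((\alpha_c,\alpha_{c'}))$ be an arbitrary symmetric matrix and write $\ell_{ic}=(\lambda_i,\alpha_c)$. The Bethe equations, the $\pi_i$ and the difference $R[u_1]-R[u_y]$ depend only on the parameters $p=(B,\ell,z)$. Let $\mathcal F$ be the free associative algebra on the $f_c$. Then $\FF=\mathcal F^{\otimes N}$ surjects onto the tensor product $\MM$ of Verma modules over $\g(B)$.

Write $\Omega=\Omega^0+\Omega^-+\Omega^+$, where $\Omega^0\in\h\otimes\h$, the term $\Omega^-$ lies in the completion of $\n_-\otimes\n_+$, and $\Omega^+$ is its flip. Let $\Delta$ denote the coproduct. Invariance of $\Omega$ gives $[\Delta f_c,\Omega^-]=-f_c\otimes\alpha_c$, that is,
\[
\Omega^-(a\otimes f_cb)=\Delta f_c\,\Omega^-(a\otimes b)-\Omega^-(f_ca\otimes b)+f_ca\otimes\alpha_cb.
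\]
Together with $\Omega^-(a\otimes1)=0$, this recursion lifts the $K_i$ to operators on $\FF_\beta$ that are polynomial in $B$ and $\ell$. If all entries of $B$ are positive, then $(\eta,\eta)>2(\rho,\eta)$ for every depth $\eta$ of height at least two. In that case $\FF=\MM$ by \cite[Prop.~9.11]{Kac}. The lifted operators therefore commute for all $p$.

\begin{lemma}\label{lem:free}
Let $N\ge n_0$. For $p$ in a dense Zariski open set, $\FF_\beta$ has a basis of vectors $F\omega_y$, where $y\in\Y_\beta$ is a Bethe solution and $F\in\mathcal F$ acts diagonally. On $F\omega_y$ the operator $K_i$ acts as $\pi_i(y)$.
\end{lemma}

\begin{proof}
The assertion is a constructible condition on $p$, so it suffices to prove it on a non-empty open set of real parameters. Take real separating sites with $\ell_{ic}<0$, and let $B$ have positive entries. The Bethe equations are the critical point equations of
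\[
\prod_{a,i}|t_a-z_i|^{-\ell_{i,c(a)}}\prod_{a<b}|t_a-t_b|^{(\alpha_{c(a)},\alpha_{c(b)})}.
\]
This function has a maximum in every bounded chamber. Such a chamber is specified by a word of colours in each of the $N-1$ intervals between the sites. We thus obtain $\dim(\mathcal F^{\otimes(N-1)})_{\beta'}$ Bethe solutions of each degree $\beta'\le\beta$, and they have distinct eigenvalues by Lemma~\ref{lem:sep}.

Each $\omega_y$ is non-zero. Indeed, suppose $y$ has $r$ zeros. The coefficient of the monomial with $f_{c(a)}$ at the site $i_a$, for distinct $i_1,\dots,i_r$, is
\[
\sum_\sigma\prod_a\frac1{t_{\sigma(a)}-z_{i_a}},
\]
where $\sigma$ runs over the colour preserving permutations. After multiplication by $\prod_{a,b}(t_b-z_{i_a})$, this is a polynomial of degree less than $r$ in each $z_{i_a}$, and it is non-zero at $z_{i_a}=t_a$. It cannot vanish on a product of $r$ disjoint sets of $r$ sites, and such sets exist because $N\ge m^2$.

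The algebra $\FF$ is a domain, so $F\mapsto F\omega_y$ is injective. The number of independent eigenvectors obtained is therefore
\[
\sum_{\beta'\le\beta}\dim\mathcal F_{\beta-\beta'}\,\dim(\mathcal F^{\otimes(N-1)})_{\beta'}=\dim\FF_\beta.\qedhere
\]
\end{proof}

From now on $\MM$ is again the module over $\g$.

\begin{cor}\label{cor:ric}
Let $N\ge n_0$, with arbitrary weights. Every joint eigenvalue $(\eps_i)$ of the $H_i$ on $\MM_\beta$ satisfies \eqref{eq:ric} for some $y\in\Y_\beta$.
\end{cor}

\begin{proof}
The corresponding eigenvalue $(\kappa_i)$ of the $K_i$ occurs on $\FF_\beta$. It is therefore a limit of eigenvalues from Lemma~\ref{lem:free}. Since $\Y_\beta$ is compact, we may pass to the limit in $R[u_1]-R[u_y]=\sum_i\kappa_i/(z-z_i)$.
\end{proof}

\subsection{The operator valued connection}

We now divide the sites into a separating set $W$ of \emph{auxiliary} sites and the remaining \emph{given} sites. The given sites may coincide with each other or lie at infinity, provided they avoid the auxiliary points. The operators $K_l$, $l\in W$, remain holomorphic in the parameters. A site at infinity contributes nothing to them or to $u_y$.

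Let $A$ be the commutative algebra generated by these $K_l$ on $\MM_\beta$. It is a finite product of local algebras.

\begin{prop}\label{prop:Y}
There is a unique $A$-valued point $Y$ of $\Y_\beta$ such that, in each local factor, $\pi_l(Y)=K_l$ for all but at most $m$ of the $l\in W$. It has the following properties.
\begin{enumerate}
\item The function $U(z)=u_Y(z)$ is, away from its poles, jointly holomorphic in $z$ and in all positions and weights.
\item For every finite site $i$ that coincides with no other, $\pi_i(Y)=K_i$ in each local factor where $\pi_i$ is defined.
\item If all sites are distinct and finite, then \eqref{eq:ric} holds with $U$ and $H_i$ in place of $u_y$ and $\eps_i$.
\end{enumerate}
\end{prop}

\begin{proof}
An injective immersion is injective on points with values in any finite-dimensional local algebra. So uniqueness follows from Lemma~\ref{lem:sep}.

For existence we work on $\FF_\beta$ and let $B$ vary as well. Let $\kappa$ be a joint eigenvalue of the auxiliary $K_l$ at a parameter $p_0$. By Lemma~\ref{lem:free} and compactness, there is $y\in\Y_\beta$ with $\pi_l(y)=\kappa_l$ whenever $\pi_l(y)$ is defined. This $y$ is unique. Hence, for $p$ near $p_0$, every Bethe solution with eigenvalue near $\kappa$ lies near $y$.

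Choose $S\subset W$ such that $(\pi_l)_{l\in S}$ is a system of coordinates at $y$. On the spectral subspace of the eigenvalues near $\kappa$, let $Y$ be the point with coordinates $(K_l)_{l\in S}$, defined by the holomorphic functional calculus. If $\Phi$ is holomorphic near $(y,p_0)$, then the operator $\Phi(Y,p)$ is holomorphic in $p$. For $p$ as in Lemma~\ref{lem:free}, it acts on $F\omega_{\tilde y}$ as $\Phi(\tilde y,p)$.

The asserted identities thus hold for a dense set of $p$, and hence for all $p$ near $p_0$. For (3) we use the form $R[u_1]-R[u_Y]=\sum_iK_i/(z-z_i)$. Since $Y$ is a function of the $K_l$, it descends to $\MM_\beta$.
\end{proof}

\begin{cor}\label{cor:nat}
The function $U(z)$ has the following properties.
\begin{enumerate}
\item It commutes with the diagonal action of $\g$.
\item If two given sites coincide, it is intertwined by every homomorphism $M_\nu\to M_{\lambda_1}\otimes M_{\lambda_2}$, where $M_\nu$ is placed at their common point.
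\item If a given site has weight zero, it is intertwined by the projection $M_0\to\CC$ that deletes the site. If a given site lies at infinity, then $U(z)$ is that of the other sites tensored with the identity.
\item Any two auxiliary sets within the same system define the same $U(z)$.
\end{enumerate}
\end{cor}

\begin{proof}
The maps in (1)--(3) intertwine the auxiliary $H_l$. On the image of such a map, compare the two points $Y$ by Lemma~\ref{lem:sep}. For (1) and (3), use the inclusions $\Y_\beta\subset\Y_{\beta'}$ for $\beta\le\beta'$. For (2), write $\nu=\lambda_1+\lambda_2-\eta$ and use the embedding $y_c\mapsto(z-z_1)^{\eta_c}y_c$. It accounts for the change in $\eps_l(1)$ and preserves $u_y$. Part (4) follows from Proposition~\ref{prop:Y}(2) and uniqueness.
\end{proof}

\section{Excluding multiple Bethe roots via Weyl reflections}\label{sec:simple}

The tuples in Corollary~\ref{cor:ric} are limits of Bethe solutions, and their zeros could have collided in the limit. This does happen on $\FF$. We show that for generic parameters it does not happen on $\MM$.

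\begin{prop}\label{prop:simple}
Let $N\ge n_0+m$. For positions and weights in a dense Zariski open set, every $y\in\Y_\beta$ that satisfies \eqref{eq:ric} for a joint eigenvalue on $\MM_\beta$ is a Bethe solution.
\end{prop}

\begin{proof}
Suppose the orders of vanishing of $y$ at $z_i$ form a depth $\eta\ne0$. Then \eqref{eq:local} gives $C(\lambda_i-\eta)=C(\lambda_i)$, and we exclude these finitely many hyperplanes. We may therefore write
\[
u_y=\sum_i\frac{\lambda_i}{z-z_i}-\sum_{a=1}^r\frac{\eta_a}{z-t_a},
\]
with all points distinct and non-zero depths $\eta_a$. Equations \eqref{eq:local} and \eqref{eq:ric} give $C(-\eta_a)=0$ and
\begin{equation}\label{eq:bal}
\Big(\eta_a,\ \sum_i\frac{\lambda_i}{t_a-z_i}-\sum_{b\ne a}\frac{\eta_b}{t_a-t_b}\Big)=0,\qquad 1\le a\le r.
\end{equation}
Let $X_N(\eta_1,\dots,\eta_r)$ be the variety of solutions $(z,\lambda,t)$ of \eqref{eq:bal} with distinct points. Each solution determines numbers $\eps_i$ by \eqref{eq:ric}.

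As equations in $\lambda$, the system \eqref{eq:bal} is affine linear of rank $r$ whenever $N\ge r$. This is because a non-zero function $\sum_ac_a\eta_a/(t_a-z)$ cannot vanish at $r$ points. So $X_N$ is irreducible, of the same dimension as the space of pairs $(z,\lambda)$. The locus in $X_N$ where $(\eps_i)$ is a joint eigenvalue on $\MM_\beta$ is closed.

There are finitely many tuples $(\eta_a)$. If the proposition fails, this locus is therefore all of $X_N$ for some tuple in which $\eta=\eta_1$ has height at least two. We derive a contradiction in three steps.

\emph{Step 1: reduction to a single zero.} Put $N'=N-r+1$ and take any point of $X_{N'}(\eta)$. Add $r-1$ sites at $\zeta_i/\epsilon$, and put $t_a=\tau_a/\epsilon$ for $a\ge2$, where the $\zeta_i$ and $\tau_a$ are distinct and non-zero. Divide the equations \eqref{eq:bal} with $a\ge2$ by $\epsilon$. The system is then holomorphic at $\epsilon=0$. There its first equation is that of $X_{N'}(\eta)$, and the others have full rank in the new weights. So it has a solution, holomorphic in $\epsilon$, whose first $N'$ weights tend to the given ones.

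As $\epsilon\to0$, the $H_i$ with $i\le N'$ tend to the Hamiltonians of the first $N'$ sites. Hence the numbers $\eps_i$ attached to our point of $X_{N'}(\eta)$ form a joint eigenvalue for these sites at some depth $\beta'\le\beta$.

Take $\beta'$ minimal, so that the eigenvector is singular. With $\Lambda=\sum_{i\le N'}\lambda_i$, the operator $\sum_iz_iH_i=\sum_{i<i'}\Omega_{ii'}$ acts on it as $C(\Lambda-\beta')-\sum_iC(\lambda_i)$. Expanding \eqref{eq:ric} at infinity gives $\sum_iz_i\eps_i=C(\Lambda-\eta)-\sum_iC(\lambda_i)$. Every value of $\Lambda$ occurs on $X_{N'}(\eta)$, so $\beta'=\eta$ on a dense open subset. By closedness, $(\eps_i)$ is a joint eigenvalue at depth $\eta$ at every point of $X_{N'}(\eta)$. For the rest of the proof $\MM$ refers to these $N'\ge n_0+1$ sites.

\emph{Step 2: a point where the tuple is unique.} Since $(\eta,\eta)=2(\rho,\eta)>0$, some colour $c$ has $(\eta,\alpha_c^\vee)\ge1$. Moreover $\eta$ is not a multiple of $\alpha_c$, because $C(-n\alpha_c)=0$ only for $n=0,1$. Set
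\[
d_1=(\eta,\alpha_c^\vee)-1,\qquad d_i=0\quad(i\ge2).
\]
Choose a point of $X_{N'}(\eta)$ with $(\lambda_i,\alpha_c^\vee)=d_i$ for all $i$, such that the sites $i\ge2$ are separating for the colours other than $c$. This is possible because \eqref{eq:bal} can be solved for $(\lambda_1,\alpha_{c'})$, with $c'\ne c$ in the support of $\eta$. Write $y_{c'}=(z-t)^{\eta_{c'}}$, $c'\in I$, for the corresponding tuple.

We claim that $y$ is the only $\tilde y\in\Y_\eta$ with $R[u_{\tilde y}]=R[u_y]$. Comparing residues gives $\pi_i(\tilde y)=\pi_i(y)$ at all but at most $m$ sites. For $i\ge2$ these equations do not involve the colour $c$, so $\tilde y_{c'}=y_{c'}$ for $c'\ne c$. With $\psi=\tilde y_c/y_c$ we then have
\[
0=R[u_{\tilde y}]-R[u_y]=\frac{(\alpha_c,\alpha_c)}{2}\cdot\frac{\psi''-(u_y,\alpha_c^\vee)\psi'}{\psi}.
\]
Hence $\psi'$ is a multiple of $(z-z_1)^{d_1}(z-t)^{-d_1-1}$. This function has residue $1$ at $t$, whereas $\psi$ is rational. So $\psi$ is constant, which proves the claim.

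\emph{Step 3: producing a second tuple.} Let $\MM^{(i)}\subset\MM$ be obtained by replacing $M_{\lambda_i}$ with its submodule of highest weight $\lambda_i-(d_i+1)\alpha_c$. The eigenvalue $(\eps_i)$ occurs in $\MM_\eta$, and therefore either in some $\MM^{(i)}$ or in $\MM/\sum_i\MM^{(i)}$.

In the first case, apply Corollary~\ref{cor:ric} to $\MM^{(i)}$ and multiply the polynomial of colour $c$ by $(z-z_i)^{d_i+1}$. The two highest weights have the same value of $C$. So we obtain $\tilde y\in\Y_\eta$ with $R[u_{\tilde y}]=R[u_y]$ and $\tilde y_c(z_i)=0$.

In the second case, $e_c$ and $f_c$ act locally nilpotently on the quotient, and $\alpha_c^\vee$ acts as $-1$ at depth $\eta$. So $e_c$ is injective there, and the eigenvalue also occurs in $\MM_{\eta-\alpha_c}$. Corollary~\ref{cor:ric} gives $\tilde y$ with $R[u_{\tilde y}]=R[u_y]$ and $\deg\tilde y_c<\eta_c$.

In both cases $\tilde y\ne y$, contradicting Step~2.
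\end{proof}

From now on all auxiliary sets have at least $n_0+m$ sites.

\begin{cor}\label{cor:res}
For each $j\in\EE$, the operator valued form $\cP^{s_j}v_j[U]\,\dd z$ has zero residue at every finite point that is not a site.
\end{cor}

\begin{proof}
Take a small disc containing no site, whose boundary avoids the poles of $U$. The integral over its boundary is holomorphic in the parameters. So we may assume that all sites are distinct and finite and that Proposition~\ref{prop:simple} applies.

Work in a local factor of $A$. By Proposition~\ref{prop:Y}(3), $Y$ reduces to a Bethe solution modulo the maximal ideal. A simple zero $t$ of colour $c$ lifts to a zero $T$ of $Y_c$ in this factor, and $U=-\alpha_c/(z-T)+r(z)$ with $r$ regular near $t$. The same identity and \eqref{eq:local} give $(\alpha_c,r(T))=0$.

The residue in question is $\cP(T)^{s_j}$ times a universal polynomial in the Taylor coefficients of $r$ at $T$. By Proposition~\ref{prop:oper}, this polynomial vanishes on the hyperplane $(\alpha_c,r(T))=0$. It is therefore divisible by $(\alpha_c,r(T))$, and the residue is zero.
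\end{proof}

\section{Hamiltonians from contour integrals}\label{sec:ham}

\subsection{Constructing the operators}

Let $\Gamma\subset\CC$ be a closed curve with a base point, at which we normalise $\cP^{s_j}$ to be $1$. Sites in $\PP^1$, possibly coinciding, are \emph{admissible} for $\Gamma$ if none lies on $\Gamma$ and those about which $\Gamma$ has non-zero winding number have level zero. Then $\cP^{s_j}$ is single-valued along $\Gamma$.

\begin{prop}\label{prop:Q}
For admissible sites there are depth preserving operators $Q_j^\Gamma$ on $\MM(\lambda)$ with the following properties.
\begin{enumerate}
\item They are holomorphic in the positions and weights.
\item They commute with each other and with the diagonal action of $\g$. For distinct finite sites they also commute with the $H_i$.
\item They satisfy parts \textup{(2)} and \textup{(3)} of Corollary~\ref{cor:nat}.
\item They obey the linear relations among the contours in the twisted homology of the complement of the sites. Applying $z\mapsto az+b$ to $\Gamma$ and to the sites multiplies $Q_j^\Gamma$ by $a^{-j}$.
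\item For every Bethe solution $y$, we have $Q_j^\Gamma\omega_y=\big(\int_\Gamma\cP^{s_j}v_j[u_y]\,\dd z\big)\omega_y$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $m$ and adjoin an auxiliary set $W$ far from $\Gamma$. Move $\Gamma$ slightly off the poles of $U$ and set
\[
\widetilde Q_W=\int_\Gamma\cP^{s_j}v_j[U]\,\dd z.
\]
Different displacements of $\Gamma$ differ by small circles about zeros of $Y$. By Corollary~\ref{cor:res} these contribute nothing. Hence $\widetilde Q_W$ is well defined, and it is holomorphic wherever $W$ is separating. By Lemma~\ref{lem:sep} and Hartogs' theorem, it extends to all auxiliary weights.

Let $W'$ be a second auxiliary set, disjoint from $W$. On the system containing both, the two constructions agree by Corollary~\ref{cor:nat}(4). By Corollary~\ref{cor:nat}(3) and continuity, their common extension descends to $\widetilde Q_{W'}$ when the weights in $W$ vanish, and to $\widetilde Q_W$ when those in $W'$ vanish. Now set all auxiliary weights to zero. It follows that $\widetilde Q_W$ and $\widetilde Q_{W'}$ descend, along the projections $M_0\to\CC$, to the same operator on $\MM(\lambda)$. This operator is $Q_j^\Gamma$. It is independent of $W$, and so is defined at all depths.

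Parts (1)--(4) hold for $\widetilde Q_W$ with $W$ separating. Here we use that $\widetilde Q_W$ lies in $A$, Corollaries~\ref{cor:nat} and~\ref{cor:res}, and the weight of $v_j$. These properties pass to the extension and then to the quotient.

For (5), add $m$ more given sites, far from $\Gamma$ and from the zeros of $y$, and fix generic auxiliary positions. By the rank statement following \eqref{eq:bal}, the weights at the $m$ new sites can be chosen as linear functions of the auxiliary weights so that $y$ remains a Bethe solution. When $W$ is separating, the $K_l$ act on the enlarged Bethe vector as $\pi_l(y)$, so $Y$ acts on it as $y$. Let the auxiliary weights tend to zero and delete the added sites. The enlarged Bethe vector projects to $\omega_y$, which proves (5).
\end{proof}

\subsection{Lifting to the enveloping algebra}

In the next statement, the weights of the sites about which $\Gamma$ winds are restricted to level zero.

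\begin{prop}\label{prop:symbol}
The operators $Q_j^\Gamma$ are given by a unique series \eqref{eq:series} whose coefficients are entire in the weights and holomorphic in the positions. Its symbol $q_j^\Gamma(z_1,x_1;\dots;z_N,x_N)$ is symmetric in the sites and satisfies the following rules.
\begin{enumerate}
\item If $z_1=z_2$, the two sites may be replaced by the single site $(z_1,x_1+x_2)$.
\item A site with $x_i=0$ or $z_i=\infty$ may be deleted.
\end{enumerate}
\end{prop}

\begin{proof}
There is a unique series representing $Q_j^\Gamma$ at generic weights. To see that its coefficients extend, double every site and consider $\MM(\lambda)\otimes\MM(\lambda')$, with highest weight vectors $\vv$ and $\vv'$.

For generic $\lambda+\lambda'$, each $M_{\lambda_i}\otimes M_{\lambda_i'}$ is a direct sum of generic Verma modules. This is because it has a Verma flag in which distinct highest weights have distinct values of $C$. The argument also applies at level zero, since $h^\vee\ne0$. By Proposition~\ref{prop:Q}(3), the operator of the doubled system is therefore given by the same series, acting through the coproduct.

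Apply this operator to $w\otimes\vv'$, where $w\in\MM(\lambda)_\beta$. The component of the result in $\vv\otimes\MM(\lambda')$ is
\[
\sum_{a,b}\phi_{ab}(\lambda+\lambda')\;E_bw\otimes F_a\vv',
\]
summed over the $E_b$ of total weight $\beta$. This expression is holomorphic in $\lambda'$ and in the positions, by Proposition~\ref{prop:Q}(1). Fix a generic $\lambda$. Then the pairing between the $E_b$ and the vectors $w$ is non-degenerate, so each $\phi_{ab}$ extends holomorphically. By continuity the series represents $Q_j^\Gamma$ at all weights.

The two rules follow from Proposition~\ref{prop:Q}(3) and uniqueness. Symmetry is clear from the construction.
\end{proof}

\section{Hamiltonian densities}\label{sec:dens}

Fix $j$, and write $q^\Gamma=q_j^\Gamma$ and $s=s_j$. Set
\[
L(z)=\sum_i\frac{x_i}{z-z_i}.
\]
We shall show that $q^\Gamma$ is the integral of a differential polynomial in $L$. Since $\g$ is infinite-dimensional, such a polynomial may have infinitely many terms, but only finitely many for each total weight of the $\n_+$-coordinates.

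\subsection{The residue at an infinitesimal site}

Add a site $(z_0,\epsilon\xi)$, where $\xi\in\g^*$ has level zero. Let $\Gamma_0$ be a small positively oriented circle about $z_0$. For this contour, normalise $\cP(z_0)=1$ and define
\[
r(\xi)=\frac1{2\pi\mathrm i}\,\frac{\partial}{\partial\epsilon}\Big|_{\epsilon=0}q^{\Gamma_0}.
\]

\begin{lemma}\label{lem:r}
We have $r(\xi)=r(\xi;L)(z_0)$, where $r(\xi;L)$ is linear in $\xi$ and is a differential polynomial of weight $j$ in $L$. It is independent of the number and positions of the sites.
\end{lemma}

\begin{proof}
Use the coordinates $w_i=1/(z_0-z_i)$. The circle may be taken arbitrarily small, and the other sites may collide or lie at infinity. So $r$ is entire in the $w_i$. By Proposition~\ref{prop:Q}(4), it does not otherwise depend on $z_0$, and it is homogeneous of degree $j$ in the $w_i$. Hence it is a polynomial in them.

Let $r_d$ be the part of its Taylor expansion that has degree $d$ in the $x_i$. Let $\mu_d$ be the multilinear part of $r$ for a system of $d$ sites. Replace each $x_i$ by $(\epsilon_1+\dots+\epsilon_d)x_i$, split the $i$th site into $d$ sites carrying the $\epsilon_ax_i$, and extract the coefficient of $\epsilon_1\cdots\epsilon_d$. Proposition~\ref{prop:symbol} gives
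\[
d!\,r_d=\sum_{i_1,\dots,i_d}\mu_d(w_{i_1},x_{i_1};\dots;w_{i_d},x_{i_d}).
\]
A site at infinity may be deleted, so $\mu_d$ is divisible by each of its $d$ position variables. In particular $r_d=0$ for $d>j$. Also $r_0=0$, since it is independent of the $w_i$ and homogeneous of degree $j\ge1$.

Expanding $\mu_d$ in monomials expresses $r_d$ as a polynomial in the sums $\sum_iw_i^nx_i$, $n\ge1$. Each such sum is a constant multiple of $\partial^{n-1}L(z_0)$, which has weight $n$. The total weight is $j$.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Suppose $\Gamma$ has winding number zero about $z_1,\dots,z_N$. Then for all $z_0\in\PP^1\setminus\Gamma$,
\[
\frac{\partial}{\partial\epsilon}\Big|_{\epsilon=0}q^\Gamma(z_0,\epsilon\xi;z_1,x_1;\dots;z_N,x_N)=\int_\Gamma\cP(z)^s\,\frac{r(\xi;L)(z)}{z-z_0}\,\dd z.
\]
\end{lemma}

\begin{proof}
Both sides are holomorphic in $z_0$ off $\Gamma$, including at the other sites, and both vanish at infinity. Move a strand of $\Gamma$ across $z_0$. The contour changes by a small circle about $z_0$. So both sides change by the same amount $\pm2\pi\mathrm i\,\cP(z_0)^sr(\xi;L)(z_0)$, with the branch of $\cP^s$ belonging to that strand.

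The difference of the two sides is thus unchanged under small deformations of $\Gamma$. It therefore extends holomorphically to all of $\PP^1$, and it vanishes by Liouville's theorem.
\end{proof}

\subsection{Proof of the conjecture}

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds for every untwisted affine Kac--Moody algebra. Moreover, $S_j(z)$ can be taken to be a normally ordered differential polynomial of weight $j+1$ in the currents $X(z)=\sum_iX^{(i)}/(z-z_i)$, $X\in\g$, independent of the number and positions of the sites.
\end{theorem}

\begin{proof}
\emph{The density.} Fix a weight $\Lambda_0$ of level one. Write $x_i=k_i\Lambda_0+\xi_i$ with $\xi_i$ of level zero, so that $L=\varphi\Lambda_0+\xi(z)$ with $\xi(z)=\sum_i\xi_i/(z-z_i)$. Let $\Gamma$ be a Pochhammer contour.

By Proposition~\ref{prop:symbol}(1), the derivative of $q^\Gamma$ in the direction $\xi_i$ at the $i$th site is given by Lemma~\ref{lem:cauchy} with $z_0=z_i$. Summing over $i$ gives
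\[
\frac{\dd}{\dd\tau}\,q^\Gamma\big((z_i,k_i\Lambda_0+\tau\xi_i)_i\big)=\int_\Gamma\cP^s\,r\big(\xi(z);\varphi\Lambda_0+\tau\xi\big)(z)\,\dd z.
\]
At $\tau=0$ the symbol is the eigenvalue on the highest weight vector. By Proposition~\ref{prop:Q}(5), this is $\int_\Gamma\cP^sv_j[\varphi\Lambda_0]\,\dd z$. Hence $q^\Gamma=\int_\Gamma\cP^s\sigma_j[L]\,\dd z$, where
\[
\sigma_j[L]=v_j[\varphi\Lambda_0]+\int_0^1r(\xi;\varphi\Lambda_0+\tau\xi)\,\dd\tau.
\]
By Lemma~\ref{lem:r}, this is a universal differential polynomial of weight $j+1$ in $L$.

Replace each coordinate of $L$ by the corresponding current, ordering the factors as in \eqref{eq:series}. The result $S_j(z)\in\hU_N$ has symbol $\sigma_j[L(z)]$ and degree at most $j+1$. Thus
\[
Q_j^\Gamma=\int_\Gamma\cP^{s_j}S_j(z)\,\dd z,
\]
and part (3) of the conjecture is Proposition~\ref{prop:Q}(5).

\emph{The commutators.} Series are determined by their action on Verma modules. So by Proposition~\ref{prop:Q}(2), all Pochhammer periods of the commutators in parts (1) and (2) of the conjecture vanish. It remains to find primitives that are polynomial in the levels. We may assume $N\ge3$, since extra sites can be added and afterwards removed by the counit.

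Put $\Pi=\prod_i(z-z_i)$ and $V_n=\Pi^{-n}\CC[z]_{\le n(N-1)}$, and let $\mathcal O=\CC[k_1,\dots,k_N]$. Expand in ordered monomials, keeping the levels as coefficients. Then the coefficients of $[X,S_j(z)]$ lie in $\mathcal O\otimes V_{j+1}$, and those of $[S_j(z),S_{j'}(w)]$ lie in $\mathcal O\otimes V_{j+1}\otimes V_{j'+1}$. Consider the two-term complex
\[
D_j\colon\mathcal O\otimes V_j\longrightarrow\mathcal O\otimes V_{j+1},
\]
with cokernel $\mathcal H_j$. At a given value of $k$, the map $D_j$ is injective unless $\cP^{-s_j}\in V_j$. This happens for only finitely many $k$.

For generic $k$, the Pochhammer contours span the twisted homology of $\CC\setminus\{z_i\}$, which is dual to the rational twisted de Rham cohomology \cite[Ch.~2]{AK}. So an element of $V_{j+1}$ with vanishing periods is $D_j$ of a rational function. Comparing orders at the $z_i$ and at infinity shows that this function lies in $V_j$. The coefficients of our commutators therefore define torsion elements of $\mathcal H_j$ and of $\mathcal H_j\otimes_{\mathcal O}\mathcal H_{j'}$, respectively.

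Both modules are locally free away from finitely many points. The complex above, and the tensor product of two such complexes, have length at most two and are split exact in positive degrees away from these points. Since $N\ge3$, the acyclicity lemma and the Auslander--Buchsbaum formula \cite[Ch.~1]{BH} show that they are resolutions and that both modules have positive depth at every closed point. Hence both modules are torsion-free, and each coefficient has primitives that are polynomial in the levels.

Finally, the commutators have finite degree, so their coefficients span a finite-dimensional space of functions. Choosing primitives linearly on this space gives $\hU_N$-valued rational functions $\mathcal A$, $\mathcal B$ and $\mathcal C$. This proves parts (1) and (2).
\end{proof}

\end{document}
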